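\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\HH}{\mathbb H}
\newcommand{\Q}{\mathbb Q}
\newcommand{\p}{\mathfrak p}
\newcommand{\calO}{\mathcal O}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{The optimal degree bound for fields of definition of arithmetic Kleinian reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Belolipetsky and Linowitz showed that the totally real field of definition of an arithmetic reflection group in hyperbolic $3$-space has degree at most $9$. We lower this bound to $4$, and we construct a polyhedron which attains it. The bound $4$ also holds in every higher dimension, where the previous bound was $25$. The same method shows that cocompact arithmetic reflection groups do not exist in dimensions greater than $12$.
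\end{abstract}

\maketitle

\section{Introduction}

In this paper a \emph{reflection group} is a discrete group generated by the reflections in the faces of a finite volume polyhedron $P$ in hyperbolic space $\HH^N$. By \cite{ABSW} and \cite{Nik07}, the arithmetic reflection groups form finitely many commensurability classes. The first invariant of such a class is a totally real number field $k$, and a classification has to begin by deciding how large the degree $n$ of $k$ can be.

For $N=3$, Agol's spectral method \cite{Agol} gave $n\le35$ in \cite{Bel09}. Belolipetsky and Linowitz \cite{BL} improved this to $n\le 9$. Together with Nikulin's work \cite{Nik11}, their theorem gives $n\le25$ in all dimensions. Linowitz \cite{Lin} later proved $n\le7$ for $N=2$. To our knowledge these are the best bounds in the literature; see \cite{Bel16} for a survey.

We settle the question for $N=3$: the largest degree is $4$ (Theorem~\ref{thm:main}). We also prove that $n\le4$ for all $N\ge4$ (Theorem~\ref{thm:higher}), so the bound valid in all dimensions drops from $25$ to $7$. Finally, we show that cocompact arithmetic reflection groups satisfy $N\le12$ (Theorem~\ref{thm:dim}). The best previous bound was $N\le 15$ (see Kolpakov \cite{Kol}), and $N\le12$ was known for congruence reflection groups \cite{Bel11}. We do not improve the bound for $N=2$, and we do not know whether degree $4$ occurs for some $N\ge4$.

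The proof uses no eigenvalue estimates. It compares two estimates for the ratio $\area(\partial P)/\vol(P)$. Hyperbolic geometry bounds this ratio from below. The ratio is also twice the area of the mirrors per unit volume, and Siegel's mean value theorem bounds that from above.

Several ideas come from earlier work. Raimbault \cite{Rai}, following Fisher and Hurtado \cite{FH}, deduced finiteness results from the fact that much of the volume of $P$ lies near $\partial P$. Ma \cite{Ma} compared the volume of the mirrors with the total volume for groups of signature $(2,n)$. Lemma~\ref{lem:area} is modelled on Atkinson's estimate for right-angled polyhedra \cite{Atk}. The use of class fields and of primes of small norm in discriminant bounds follows \cite{CF} and \cite{BL}.

The example and the basic inequality are in Section~\ref{sec:main}. Sections~\ref{sec:disc} and~\ref{sec:quintic} complete the proof for $N=3$, and Section~\ref{sec:higher} treats $N\ge4$. The numerical work consists of evaluating explicit functions and factoring a few quintic polynomials modulo small primes.

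\section{Preliminaries}\label{sec:prelim}

Let $\Gamma$ be an arithmetic reflection group in $\HH^N$, $N\ge3$, with fundamental polyhedron $P$. By \cite[Lemma 7]{Vin67} there are a totally real field $k$ and a quadratic space $(V,Q)$ over $k$, of dimension $m=N+1$, such that $\Gamma\subset\mathrm O(V)$ is commensurable with the stabilizer of an $\calO_k$-lattice. The form has signature $(N,1)$ at one real place $\sigma$ and is positive definite at the others. We call $k$ the \emph{totally real field of definition}. If $k\neq\Q$, then $P$ is compact.

We write $n$ and $d$ for the degree and discriminant of $k$, and we put $X=\log d$. The norm of a finite prime $\p$ is always denoted by $q$.

Put $B(x,y)=Q(x+y)-Q(x)-Q(y)$. A \emph{root} is a vector of $V$ whose reflection lies in $\Gamma$. If $x,y$ are roots, then $Q(x)$ is totally positive. Since the product of the two reflections has integral trace,
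\begin{equation}\label{eq:integral}
B(x,y)^2/Q(x)Q(y)\in\calO_k .
\end{equation}

For $N=3$, the \emph{field of definition} of the Kleinian group $\Gamma$ is $K=k(\sqrt{\det B})$ \cite[Chapter 10]{MR}. It has degree $2n$ and one complex place, which lies over $\sigma$. Let $S$ be the set of finite primes ramified in $K/k$. The absolute discriminant of $K$ is $d^2D$, where $D=\prod_{\p\in S}q^{\delta_\p}$. Here $\delta_\p=1$ for odd $\p$ and $\delta_\p\ge2$ for dyadic $\p$. If $S$ contains no dyadic prime, Hilbert reciprocity gives
\begin{equation}\label{eq:recip}
\prod_{\p\in S}\Big(\frac u\p\Big)=\sgn\sigma(u)\quad(u\in\calO_k^\times),\qquad\text{and in particular}\quad D\equiv3\pmod4 .
\end{equation}

Let $H$ be the maximal elementary abelian $2$-extension of $k$ unramified at all finite primes. Let $H_0$ be its maximal totally real subfield, and put
\[t=[H:k],\qquad h=[H_0:k].\]
Thus $t$ and $h$ are the orders of the narrow and the wide class group modulo squares. We say that $\p$ is \emph{$H$-split} if it splits completely in $H$. The following facts are standard; the first is due to Armitage and Fr\"ohlich \cite{AF}.

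\begin{lem}\label{lem:class}
\textup{(a)} We have $t\le2^{\lfloor n/2\rfloor}h$. If $n=5$ and $h=1$, some real place of $k$ is unramified in $H$.

\textup{(b)} Exactly $t$ totally positive classes in $k^\times/k^{\times2}$ have even valuation at every prime.

\textup{(c)} For $s>1$ we have $h\le(n!\,n^{-n}\sqrt d\,)^s\prod_\p(1+q^{-s})$.
\end{lem}

\begin{proof}
The elements whose square roots generate $H$ have trivial Hilbert symbols with each other at all finite primes. So their sign vectors form a self-orthogonal subspace of $\mathbb F_2^n$, of order $t/h$. A self-orthogonal subspace of dimension at most $2$ has support of even size. This proves (a).

The group of all classes with even valuations has order $2^nh$, and its sign map has cokernel of order $t/h$. This proves (b).

By Minkowski's theorem, each ideal class modulo squares contains a squarefree integral ideal of norm at most $n!\,n^{-n}\sqrt d$. This proves (c).
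\end{proof}

We use Odlyzko's bounds in Poitou's unconditional form \cite{Poi,BD}. Let $F(x)=9(\sin x-x\cos x)^2/x^6$ and $y>0$. A field $E$ of degree $n_E$ with $r_E$ real places satisfies
\begin{equation}\label{eq:poitou}
\log |d_E|\ge\alpha_yn_E+\beta_yr_E-\frac{12\pi}{5y}+\sum_{\mathfrak P}w_y(N\mathfrak P),\qquad
w_y(q)=4\sum_{j\ge1}\frac{F(jy\log q)\log q}{1+q^j},
\end{equation}
where $\gamma$ is Euler's constant and
\[\alpha_y=\gamma+\log4\pi-\int_0^\infty\frac{1-F(yx)}{\sinh x}\,dx,\qquad \beta_y=1-\int_0^\infty\frac{1-F(yx)}{2\cosh^2(x/2)}\,dx .\]

With one exception we take $y=0.9$ and write $w=w_{0.9}$. Then $\alpha_y>2.692$, $\beta_y>0.708$ and $12\pi/5y<8.378$. We have $q^2w(q)>25$ for prime powers $7\le q<50$, and the following lower bounds:
\[
\begin{array}{c|ccccccccccccc}
q&2&3&4&5&7&8&9&11&13&16&17&23&25\\ \hline
w(q)&1.45&1.11&.88&.73&.51&.44&.38&.29&.22&.16&.14&.08&.07
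\end{array}
\]

Let $k\subset E\subset H$. Put $g=[E:k]$, and let $r$ be the number of real places of $k$ unramified in $E$. Put $w_E(\p)=w(q)$ if $\p$ splits completely in $E$, and $w_E(\p)=\frac12w(q^2)\le w(q)$ otherwise. Applying \eqref{eq:poitou} to $k$, $E$ and $K$ gives
\begin{align}
X&\ge3.4n-8.378+\textstyle\sum_\p w(q),\label{eq:k}\\
X&\ge2.692n+0.708r-8.378/g+\textstyle\sum_\p w_E(\p),\label{eq:E}\\
2X+\log D&\ge6.8n-9.794+\textstyle\sum_{\mathfrak P\subset\calO_K}w(N\mathfrak P).\label{eq:K}
\end{align}

The least discriminants of totally real fields of degrees $5,6,7$ are $14641$, $300125$ and $20134393$ \cite{Voi}. Lastly, the primes of $k$ over a rational prime have total residue degree at most $n$. Hence
\begin{equation}\label{eq:tails}
\sum_{q>50}q^{-2}<0.005n,\qquad\sum_{q>50}(q^{-2}+q^{-3/2})<0.06n,
\end{equation}
where the sums run over primes of $k$. For $n=5$ we get in the same way $\prod_{q\ge23}(1+q^{-2})<1.06$.

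\section{Main theorem}\label{sec:main}

\begin{thm}\label{thm:main}
Every arithmetic Kleinian reflection group has a field of definition $K$ with $[K:\Q]\le8$, and equality occurs.
\end{thm}

\begin{cor}
The degrees of the totally real fields of definition of arithmetic reflection groups in $\HH^3$ are exactly $1,2,3$ and $4$.
\end{cor}

Examples of degree at most $3$ are classical \cite{Vin67}. Prisms over quartic fields which are only quasi-arithmetic appear in \cite{BY}. We begin with an arithmetic example. Put
\[\varphi=2\cos(\pi/5),\qquad z=2\cos(\pi/30),\qquad v=2\varphi^{-1}\cos(\pi/15).\]

\begin{prop}\label{prop:example}
The matrix
\[
G=\begin{pmatrix}
2&-\varphi&0&0&-z(v+1)&-zv\\
-\varphi&2&-1&0&0&-z(v+1)\\
0&-1&2&-z&0&0\\
0&0&-z&2&-1&0\\
-z(v+1)&0&0&-1&2&-\varphi\\
-zv&-z(v+1)&0&0&-\varphi&2
\end{pmatrix}
\]
is the Gram matrix of a compact Coxeter polyhedron in $\HH^3$. Its reflection group is arithmetic, with totally real field of definition $k=\Q(\cos(\pi/15))$ of degree $4$.
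\end{prop}

\begin{proof}
The involution $i\mapsto7-i$ splits $G$ into two $3\times3$ blocks, with determinants
\[(2\mp zv)(3\mp2z)-(\varphi\pm z(v+1))^2(2\mp z).\]
We have $\varphi^2=\varphi+1$, $z^2=2+\varphi v$ and $v^2=(2-\varphi)v+1$. These relations give $z^2v=(1+\varphi)v+\varphi$ and $z^2(v+1)^2=3+3\varphi+(3+4\varphi)v$. Substituting, we find that both determinants vanish. So $G$ has rank at most $4$.

The leading $3\times3$ block is of type $H_3$, and all its conjugates are positive definite. The leading $4\times4$ minor is $12-4\varphi^2-z^2(4-\varphi^2)\approx-3.94$. Its other conjugates are approximately $2.48$, $0.61$ and $9.85$. Thus $G$ has signature $(3,1)$, and it becomes positive semidefinite under every embedding which is nontrivial on $k$.

Since $zv>2$, Vinberg's existence theorem \cite[Theorem 2.1]{Vin85} shows that $G$ is the Gram matrix of a Coxeter polyhedron. The elliptic triples are
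\[123,\ 124,\ 134,\ 235,\ 245,\ 346,\ 356,\ 456.\]
Each of the twelve elliptic pairs lies in exactly two of them. So every edge has two vertices, and the polyhedron is compact.

All entries of $G$ are totally real. Those joining $\{1,2,3\}$ to $\{4,5,6\}$ lie in $z\calO_k$, and the others lie in $\calO_k$. Hence the cyclic products are algebraic integers, and they generate $\Q(z^2)=k$. Together with the semidefiniteness of the conjugates, this is Vinberg's criterion for arithmeticity \cite{Vin67}.
\end{proof}

We now turn to the upper bound. Its geometric part is the following lemma.

\begin{lem}\label{lem:area}
A compact Coxeter polyhedron $P\subset\HH^N$ satisfies $\area(\partial P)>(N-1)\vol(P)$. If $N=3$, then $\vol(P)<\log(3/2)\area(\partial P)$.
\end{lem}

\begin{proof}
The gradient of a Busemann function is a unit vector field with divergence $N-1$. This gives the first inequality.

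Let $N=3$. Suppose that $P$ has $f$ faces and boundary area $A$. The polyhedron is simple, so it has $3f-6$ edges. Its face angles are at most $\pi/2$, so a face with $j$ sides has area at least $(j-4)\pi/2$. Summing over the faces gives $f\le A/\pi+6$.

Suppose first that some face has area at least $2\pi/3$. Let $o$ be one of its vertices, and let $\rho$ be the distance from $o$. The field $\frac12\tanh\rho\,\partial_\rho$ has divergence greater than $1$. Consider a face $\Delta$ whose plane is at distance $\ell$ from $o$. On $\Delta$ the normal component of the field is $\tanh\ell/(2\cosh s)$, where $s$ is the distance from the foot of the perpendicular. Among plane regions of a given area, a disc centred at the foot maximizes $\int 1/\cosh s$. By this and by concavity, the flux through $\Delta$ is at most
\[\pi\log\Big(1+\frac{\area\Delta}{2\pi}\Big)\le\kappa+\frac{\area\Delta}3,\qquad\kappa=\pi\Big(\log\frac32-\frac13\Big).\]
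The three faces through $o$ carry no flux. Therefore
\[\vol(P)<(A/\pi+3)\kappa+(A-2\pi/3)/3=A\log(3/2)+3\kappa-2\pi/9,\]
and $3\kappa<2\pi/9$.

Suppose now that all faces have area less than $2\pi/3$. Then each has at most five sides, so $f\le12$ and $A<8\pi$. For a ball of radius $\rho$, the ratio of volume to area is $(\sinh2\rho-2\rho)/(4\sinh^2\rho)$. This increases with $\rho$ and is less than $0.33$ when the area is $8\pi$. The isoperimetric inequality in $\HH^3$ gives $\vol(P)<0.33A$.
\end{proof}

Next we describe the roots locally. Fix $\p$, and let $\calO$ be the ring of integers of $k_\p$, with uniformizer $\varpi$. Call a pair of lattices in $V\otimes k_\p$ \emph{admissible} if
\[\varpi L_0\subset L_1\subset L_0,\qquad Q(L_0)\subset\calO,\qquad Q(L_1)\subset\varpi\calO,\qquad B(L_0,L_1)\subset\varpi\calO .\]
Such pairs are familiar from Bruhat--Tits theory.

Scale each root so that $Q$ has valuation $0$ or $1$ on it. Let $\Lambda_i$ be the $\calO$-span of the roots of valuation $i$. By \eqref{eq:integral}, the pair $(\Lambda_0+\Lambda_1,\varpi\Lambda_0+\Lambda_1)$ is admissible. Enlarge it to a maximal admissible pair $(L_0,L_1)$, and give $L_i$ the form $Q_i=\varpi^{-i}Q$. Every root is $\Gamma$-equivalent to a normal of a face of $P$. So for almost all $\p$ the lattice $L_0$ is unimodular, is spanned by these normals, and satisfies $L_1=\varpi L_0$.

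Give $L_i$ measure $1$, and let $\det L_i$ be the determinant of the bilinear form of $Q_i$. Define
\[\nu_\p^i=|\det L_i|_\p^{1/2}\max_{u\in\calO^\times}\ \lim_{j\to\infty}q^j\meas\{x\in L_i:Q_i(x)\equiv u\bmod\varpi^j\}.\]
Let $s_j$ be the volume of the unit $j$-sphere, and put $c_m=(2\pi)^{m/2}/\Gamma(m/2)=2^{m/2-1}s_N$.

\begin{prop}\label{prop:siegel}
If $k\ne\Q$, then
\[\frac{\area(\partial P)}{\vol(P)}\le\frac{s_{N-1}}{s_N}\cdot\frac{t\,c_m^n}{d^{N/2}}\prod_\p(\nu^0_\p+\nu^1_\p).\]
For any one prime which is not $H$-split, the factor $\nu_\p^0+\nu_\p^1$ may be replaced by $\max(\nu_\p^0,\nu_\p^1)$.
\end{prop}

\begin{proof}
Let $a$ be the value of $Q$ on a root, and let $Y$ be the quadric $Q=a$. Choose a basis of $V$. At each place $v$ put
\[\omega_v=|\det B|_v^{1/2}\,|a|_v^{1-m/2}\,|dx/dQ|_v .\]
This measure on $Y(k_v)$ does not depend on the basis, and it is unchanged by rescaling $x$ or $Q$. By the product formula, $d^{-N/2}\prod_v\omega_v$ is the Tamagawa measure of $Y$. At a real place, $\omega_v$ is $2^{m/2-1}$ times the standard measure on the unit sphere or hyperboloid.

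Write $v_\p(a)=2j+i$ with $i\in\{0,1\}$, and put $\Omega_\p=Y(k_\p)\cap\varpi^jL_i$. Then $\omega_\p(\Omega_\p)\le\nu_\p^i$. The set $\Omega=\prod\Omega_\p$ contains every root $x$ with $Q(x)=a$.

Since $m\ge4$, the group $\Spin(V)$ and the stabilizers $\Spin(x^\perp)$ are simply connected and semisimple, with Tamagawa number $1$. The rational and the adelic points of $\Spin(V)$ act transitively on those of $Y$, and strong approximation holds. Let $\Lambda\subset\Spin(V)(k)$ be the stabilizer of all the local lattices. Siegel's mean value theorem (see \cite[Chapter IV]{Weil}, \cite{BR}) then states the following. For a bounded measurable function $\psi$ of compact support on $Y(k_\sigma)$, the average of $\sum_{x\in Y(k)\cap\Omega}\psi(gx)$ over $g\in\Spin(N,1)/\Lambda$ equals
\[d^{-N/2}c_m^{n-1}\prod_\p\omega_\p(\Omega_\p)\int\psi\,d\omega_\sigma .\]

Fix a ball $U\subset\HH^N$, and take $\psi(x)=\area(x^\perp\cap U)$. The unit spacelike vectors orthogonal to a point of $U$ form a unit $(N-1)$-sphere. So Fubini's theorem gives
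\[\int\psi\,d\omega_\sigma=2^{m/2-1}s_{N-1}\vol(U)=c_m\frac{s_{N-1}}{s_N}\vol(U).\]
The image of $\Lambda$ is commensurable with $\Gamma$, and $\pm x$ define the same mirror. Hence the average is at least $2\vol(U)$ times the area, per unit volume, of the mirrors of $\Gamma$ whose roots have square class $a$. The area of all mirrors per unit volume is $\area(\partial P)/(2\vol P)$.

It remains to sum over the square classes $a$. By Lemma~\ref{lem:class}(b), at most $t$ of them have a given parity vector $(v_\p(a)\bmod2)_\p$. This proves the inequality.

The ideal $(a)$ is trivial in the narrow class group. A prime which is not $H$-split is not a square in that group. So the parity at such a prime is determined by the other parities, which proves the last assertion.
\end{proof}

\begin{lem}\label{lem:local}
\textup{(a)} If $m=4$, then $\nu_\p^0+\nu_\p^1\le b_\p$, where
\[
b_\p=\begin{cases}
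3/2&\text{if $\p$ splits in $K$ and $q=2$,}\\
1&\text{if $\p$ splits in $K$ and $q>2$,}\\
1+q^{-2}&\text{if $\p$ is inert in $K$,}\\
q^{-\delta/2}(1+q^{-1}+2q^{-\delta})&\text{if $\p\in S$ and $\delta=\delta_\p$.}
\end{cases}
\]
In the last case $\max(\nu_\p^0,\nu_\p^1)\le q^{-\delta/2}(1+q^{-\delta})$.

\textup{(b)} If $m\ge5$, then $\nu_\p^0+\nu_\p^1\le b'_\p$, where $b'_\p=1+q^{-2}$ for odd $\p$ and $b_\p'=1+3/q$ for dyadic $\p$. If $m$ is odd, then $\nu_\p^0+\nu_\p^1\le|2|_\p^{1/2}b'_\p$.

\textup{(c)} If $m\ge14$, then $\nu_\p^0+\nu_\p^1\le1+q^{-6}$.
\end{lem}

\begin{proof}
The forms $Q_0$ and $Q_1$ induce quadratic forms on $L_0/L_1$ and $L_1/\varpi L_0$. Let $m_0$ and $m_1$ be the dimensions of these spaces, so that $m_0+m_1=m$. The situation is symmetric, since $(L_1,\varpi L_0)$ is a maximal admissible pair for $Q_1$. So we may assume $m_0\ge m_1$. If $m_1=0$, then $\nu_\p^1=0$.

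Neither reduced form has a nonzero isotropic vector in the radical of its bilinear form. Indeed, such a vector of $L_0/L_1$ could be added to $L_1$, and symmetrically for the other form. Hence the $i$th reduced bilinear form is nondegenerate unless $q$ is even and $m_i$ is odd. When it is nondegenerate, Hensel's lemma computes the limit defining $\nu^i_\p$. It is $q^{1-m_i}$ times the number of solutions of $Q_i=u$ in the reduced space.

(a) Suppose $m_1=0$. Then $\p$ is unramified in $K$, and $\nu^0_\p=1-\chi q^{-2}$. Here $\chi=1$ if $\p$ splits and $\chi=-1$ if it is inert.

Suppose $m_1=2$. Then $L_0$ is the orthogonal sum of a unimodular and a $\varpi$-modular plane. Put $\epsilon_i=1$ if the $i$th reduced plane is isotropic, and $\epsilon_i=-1$ otherwise. Again $\p$ is unramified, with $\chi=\epsilon_0\epsilon_1$, and $\nu_\p^i=q^{-1}(1-\epsilon_i/q)$. The sum is $2/q$ if $\p$ is inert, and at most $2(q+1)/q^2$ if $\p$ splits.

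Suppose $m_1=1$. The ternary reduced form has a nonzero isotropic vector, which is not in the radical. So $L_0=\Pi\perp W$ and $L_1=\varpi\Pi\perp W'$, where $\Pi$ is a hyperbolic plane. The lattice $W$ has a basis $x_0,x_1$ with $v_\p(Q(x_i))=i$ and $B(x_0,x_1)\in\varpi\calO$. Thus $Q|_W$ is a unit multiple of the homogenization of an Eisenstein polynomial. Comparing discriminants, we see that $\p\in S$. Moreover $(W,Q_0)$ and $(W',Q_1)$ are both unit multiples of the norm form on the integers of $K_\p$.

The local conductor is $\varpi^\delta$. So the set on which either binary form is congruent to a given unit modulo $\varpi^j$ has measure $q^{-j}$ if $j<\delta$, and at most $2q^{-j}$ if $j\ge\delta$. The values of $xy$ on $\calO^2$ have density $(1-q^{-1})(v_\p(c)+1)$ at $c\in\calO$. Those of $\varpi xy$ have density $(q-1)v_\p(c)$. Integrating over $W$ and $W'$, we obtain
\begin{align*}
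\nu_\p^0&\le q^{-\delta/2}(1-q^{-1})\Big(\sum_{j\ge0}q^{-j}+\sum_{j\ge\delta}q^{-j}\Big)=q^{-\delta/2}(1+q^{-\delta}),\\
\nu_\p^1&\le q^{-1-\delta/2}(q-1)\Big(\sum_{j\ge1}q^{-j}+\sum_{j\ge\delta}q^{-j}\Big)=q^{-\delta/2}(q^{-1}+q^{-\delta}).
\end{align*}

(b) For odd $\p$, counting solutions gives $\nu_\p^i\le q^{-m_{1-i}/2}(1+q^{-\lfloor m_i/2\rfloor})$. So the sum is at most $1+q^{-2}$ if $m_1=0$. It is at most $3^{-1/2}\cdot\frac{10}9+\frac29<1$ if $m_1=1$, and at most $\frac89$ if $m_1\ge2$.

For any $\p$, let $a_1\le\dots\le a_m$ be the valuations of the elementary divisors of the bilinear form of $(L_i,Q_i)$. At least $m_{1-i}$ of them are positive. If $\xi$ is an additive character of $\calO$ of conductor $\varpi^j$, then
\[\Big|\int_{L_i}\xi(Q_i(x))\,dx\Big|^2\le\meas\{x\in L_i:\varpi^{-i}B(x,L_i)\subset\varpi^j\calO\}=\prod_lq^{-\max(j-a_l,0)}.\]
Expanding the density in characters, we get
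\begin{equation}\label{eq:gauss}
\nu_\p^i\le\prod_lq^{-a_l/2}+\sum_{j\ge1}(1-q^{-1})q^j\prod_lq^{-\max(j,a_l)/2}.
\end{equation}
If $m$ is odd, then $a_m\ge v_\p(2)$, because the form is alternating modulo $2$. Put $\lambda=|2|_\p^{1/2}$ for odd $m$ and $\lambda=1$ for even $m$. Bounding the factors with $l=m$ by $\lambda$ gives
\[\nu_\p^i\le\lambda\big(q^{-\max(m_{1-i}-1,0)/2}+q^{-1}\big).\]
Since $m_0\ge3$, the sum is at most $\lambda(1+3/q)$.

(c) Here \eqref{eq:gauss} gives $\nu_\p^i\le q^{-m_{1-i}/2}+q^{-6}$. If $m_1>0$, the sum is less than $1$.
\end{proof}

For $N=3$ we have $c_4=4\pi^2$ and $s_2/s_3=2/\pi$. Also $\pi/(2\log\frac32)>3.874>e^{1.354}$. The three preceding results therefore give the criterion which we shall use.

\begin{cor}\label{cor:crit}
If $N=3$ and $k\ne\Q$, then
\[R:=t\,(4\pi^2)^nd^{-3/2}\prod_\p b_\p>3.874,\qquad\text{so that}\quad\log R>1.354 .\]
If $\p\in S$ is not $H$-split, the same holds for $\tau_\p R$, where $\tau_\p=(1+q^{-\delta_\p})/(1+q^{-1}+2q^{-\delta_\p})$. We have $\tau_\p\le\frac23,\frac23,\frac34,\frac45$ for $q=2,3,5,7$ respectively.
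\end{cor}

\section{Discriminant bounds and class numbers}\label{sec:disc}

In this section and the next we assume that $N=3$ and $n\ge5$, and we contradict Corollary~\ref{cor:crit}.

We start with large class groups. Put $b_q^*=3/2$ for $q=2$, $b^*_q=2/\sqrt3$ for $q=3$, and $b_q^*=1+q^{-2}$ for $q\ge4$. Then $R\le R^*:=t(4\pi^2)^nd^{-3/2}\prod_\p b_q^*$.

\begin{lem}\label{lem:large}
If $k$ is any totally real field with $n\ge5$ and $h\ge256$, then $\log R^*<1.21$.
\end{lem}

\begin{proof}
Apply \eqref{eq:poitou} to $H_0$ with $y=0.1$. Since $F(x)\ge1-x^2/5$, we get
\[X\ge4.093n-0.3+\tfrac12\textstyle\sum_\p w_{0.1}(q^2).\]
Now use Lemma~\ref{lem:class}(a), Lemma~\ref{lem:class}(c) with $s=3/2$, and $n!\,n^{-n}\le e^{1-n}\sqrt n$. This gives
\[\log R^*\le-0.546n+1.725+\tfrac34\log n+\sum_\p\big(\log b_q^*+\log(1+q^{-3/2})-\tfrac38w_{0.1}(q^2)\big).\]

We have $w_{0.1}(4)>1.52$ and $w_{0.1}(9)>0.97$. So the summand is less than $0.14$ for $q=2$ and negative for $q=3$. For $4\le q<50$ it is negative because
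\[\tfrac38w_{0.1}(q^2)\ge\frac{2.6\log q}{1+q^2}\ge q^{-2}+q^{-3/2}.\]
By \eqref{eq:tails} the sum is at most $0.2n$. Hence $\log R^*\le-0.346n+1.725+\frac34\log n<1.21$.
\end{proof}

For the other fields we add to $\log R$ the nonnegative difference of the two sides of \eqref{eq:K} with weight $\mu$, and that of \eqref{eq:k} with weight $\lambda$. A prime $\p$ then contributes
\[\log b_\p+\mu\delta_\p\log q-\mu\sum_{\mathfrak P\mid\p}w(N\mathfrak P)-\lambda w(q),\]
where $\delta_\p=0$ for $\p\notin S$. We take $(\mu,\lambda)=(0.45,0.13)$ and $(\mu,\lambda)=(0.2,0.04)$.

For both choices, the values of $w$ in Section~\ref{sec:prelim} show that the contribution of a prime $\p\notin S$ with $q<50$ is negative. The remaining primes outside $S$ contribute at most $0.005n$ in total. We obtain
\begin{align}
\log R&\le\log t+0.179n+5.497-0.47X+\textstyle\sum_{\p\in S}e_\p,\label{eq:M1}\\
\log R&\le\log t+2.185n+2.294-1.06X+\textstyle\sum_{\p\in S}e'_\p.\label{eq:M2}
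\end{align}
Here, with $\delta=\delta_\p$,
\begin{align*}
e_\p&=\log(1+q^{-1}+2q^{-\delta})-0.05\,\delta\log q-0.58w(q),\\
e'_\p&=\log(1+q^{-1}+2q^{-\delta})-0.3\,\delta\log q-0.24w(q).
\end{align*}
These numbers have the following upper bounds:
\[
\begin{array}{c|cccccccc}
q&2\ (\delta=2)&2\ (\delta\ge3)&3&5&7&9&11&\text{other}\\ \hline
e_\p&-.21&-.21&0&-.033&0&0&0&0\\
e'_\p&-.07&-.41&.098&-.187&-.349&-.46&-.54&-.61
\end{array}
\]

\begin{prop}\label{prop:reduce}
We have $n=5$, $h=1$ and $t\le2$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:large}, $h\le128$. Substitute \eqref{eq:E} into \eqref{eq:M2}. Each $\p\in S$ now contributes $e'_\p-1.06w_E(\p)$, which is negative.

By \eqref{eq:recip}, $S$ contains a prime $\p_0$ which is dyadic or has norm $q\equiv3\pmod4$. Put $\tau=1$ if $\p_0$ is $H$-split, and $\tau=\tau_{\p_0}$ otherwise. We claim that
\[e'_{\p_0}-1.06w_E(\p_0)+\log\tau\le-0.5 .\]
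For $q=2$ this follows from $w_E\ge0.44$. For $q=3$ or $7$ and $\p_0$ $H$-split, it follows from $w_E=w(q)$. If $\p_0$ is not $H$-split, the left side is at most $0.098-0.201-0.405$ for $q=3$, and at most $-0.349-0.223$ for $q=7$. For the other possible norms it follows from the table. Therefore
\begin{equation}\label{eq:M3}
\log(\tau R)\le\log t-0.668n-0.75r+8.881/g+1.794 .
\end{equation}

If $2\le h\le128$, take $E=H_0$, so that $g=h$ and $r=n$. By Lemma~\ref{lem:class}(a), the right side of \eqref{eq:M3} is at most $-3.909+\log h+8.881/h<1.23$. So $h=1$ and $t\le2^{\lfloor n/2\rfloor}$.

The following table excludes all remaining cases other than $n=5$, $t\le2$.
\[
\begin{array}{c|c|c|c|c}
n&t&\text{input}&\text{inequality}&\text{upper bound}\\ \hline
\ge8&\text{any}&X\ge3.4n-8.378&\eqref{eq:M1}&0.86\\
7&\le8&d\ge20134393&\eqref{eq:M1}&0.93\\
6&\le2&d\ge300125&\eqref{eq:M1}&1.34\\
6&4&X\ge14.057\text{ by \eqref{eq:E}},\ E=H&\eqref{eq:M1}&1.351\\
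6&8&E=H,\ r\ge0&\eqref{eq:M3}&0.98\\
5&4&E=H,\ r\ge1&\eqref{eq:M3}&1.32
\end{array}
\]
In the last row, $r\ge1$ by Lemma~\ref{lem:class}(a).
\end{proof}

\section{Quintic fields}\label{sec:quintic}

Now $n=5$ and $h=1$. If $t=1$ and $d\ge65657$, then \eqref{eq:M1} gives $\log R<1.18$. If $t=2$, then \eqref{eq:M1}, \eqref{eq:M2} and \eqref{eq:E} yield
\begin{gather}
\log R\le7.086-0.47X+\sum_{\p\in S}e_\p,\qquad\log R\le13.913-1.06X+\sum_{\p\in S}e'_\p,\label{eq:five}\\
X\ge9.979+\sum_{\p\ H\text{-split}}w(q).\label{eq:split}
\end{gather}

\begin{prop}
We have $d<101833$.
\end{prop}

\begin{proof}
Otherwise $t=2$ and $X>11.531$. Let $S_0$ be the set of primes in $S$ of norm $2$, $3$ or $5$. If some $\p\in S_0$ is not $H$-split, the first inequality of \eqref{eq:five} gives
\[\log(\tau_\p R)\le1.667+e_\p+\log\tau_\p<1.35 .\]
So all primes of $S_0$ are $H$-split. From now on we use the second inequality of \eqref{eq:five}.

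Suppose that $S_0$ has at least two elements, one of them of norm $2$ or $3$. Then \eqref{eq:split} gives
\[\log R\le3.336+\sum_{\p\in S_0}(e'_\p-1.06w(q))\le3.336-1.07-0.96<1.31 .\]
So $S_0$ either is a single prime of norm $2$ or $3$, or consists of primes of norm $5$. We have $\log R\le1.691+\sum_Se'_\p$, and it suffices to show that $\sum_Se'_\p\le-0.34$.

Suppose $S\ne S_0$. If $S_0$ has no prime of norm $3$, the sum is at most $-0.349$. If it has one, then $S\setminus S_0$ is not a single prime of norm $7$, by \eqref{eq:recip}. So the sum is at most $0.098-0.46$.

Suppose $S=S_0$. By \eqref{eq:recip}, $S$ is a single prime of norm $2$ or $3$. If $\delta_\p\ge3$, the sum is at most $-0.41$. Otherwise $D\in\{3,4\}$. In this last case \eqref{eq:K} gives $X>12.1$, and \eqref{eq:five} gives $\log R<1.19$.
\end{proof}

By \cite{DyD} there are nine totally real quintic fields with $d<101833$. They are listed below. In each case $\calO_k=\mathbb Z[\theta]$ for a root $\theta$ of the polynomial, so the primes are found by factoring it. The last column gives all prime norms below $23$ for the first four fields, and all prime norms below $11$ for the last three.
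\[
\begin{array}{c|l|l}
d&\text{polynomial}&\text{small norms}\\ \hline
14641&x^5+x^4-4x^3-3x^2+3x+1&11\\
24217&x^5-5x^3-x^2+3x+1&5,17,17\\
36497&x^5-2x^4-3x^3+5x^2+x-1&3,13\\
38569&x^5-5x^3+4x-1&7,11,11,13,17\\
65657&x^5-x^4-5x^3+2x^2+5x+1&\\
70601&x^5-x^4-5x^3+2x^2+3x-1&\\
81509&x^5-x^4-5x^3+3x^2+5x-2&2,9\\
81589&x^5-6x^3+8x-1&2\\
89417&x^5-6x^3-x^2+8x+3&3,5
\end{array}
\]

For four of these fields, the signs of $-1$, $\theta$, $\theta+1$ and the following two units generate $\{\pm1\}^5$:
\[
\begin{array}{ll@{\qquad\quad}ll}
14641:&\theta-1,\ \theta^2-2;&24217:&\theta-1,\ \theta^2-\theta-1;\\
65657:&\theta^2-2,\ \theta^2-\theta-1;&70601:&\theta-1,\ \theta^2+\theta-1.
\end{array}
\]
So these fields have $t=h=1$. This excludes $65657$ and $70601$.

For the remaining seven fields we write \eqref{eq:K} as
\begin{equation}\label{eq:D}
D\ge3.25\cdot10^{10}\,d^{-2}\exp\Big(\sum_{\mathfrak P}w(N\mathfrak P)\Big).
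\end{equation}
We describe $S$ by the norms of its primes.

\smallskip\noindent\emph{The fields $81509$ and $81589$.}
Here we may assume $t=2$. By \eqref{eq:split}, the prime $\p$ of norm $2$ is not $H$-split. If $\p\in S$, then \eqref{eq:five} gives $\log(\tau_\p R)<1.16$. If $\p\notin S$, then \eqref{eq:D} gives $D>11$. All primes of $S$ then have norm at least $9$, so $\sum e'_\p\le-0.61$ and $\log R<1.32$.

\smallskip\noindent\emph{The field $89417$.}
Again we may assume $t=2$. By \eqref{eq:D}, $S$ is not contained in $\{3,5\}$. By \eqref{eq:recip}, $S\ne\{3,11\}$. So $\sum e'_\p\le-0.51$ and $\log R<1.32$.

\smallskip
For the first four fields we use Corollary~\ref{cor:crit} directly. We have
\begin{equation}\label{eq:direct}
R\le c\prod_{\p\notin S,\ q<23}(1+q^{-2})\prod_{\p\in S}b_\p,\qquad c=57.38,\ 26.98,\ 29.16,\ 26.84
\end{equation}
respectively, where we allow $t=2$ for the last two. In all four fields $2$ is inert. If $2\in S$, its factor $b_\p<0.033$ makes $R$ too small. So $S$ consists of odd primes, and \eqref{eq:recip} applies. For these primes $b_\p=(1+3/q)q^{-1/2}$, which decreases with $q$ and is less than $1$ for $q>3$. We write $(p,j)$ for the prime $(p,\theta-j)$.

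\smallskip\noindent\emph{The field $14641$.}
Here $D>151$, and every prime norm other than $11$ is $\pm1$ modulo $11$. The set $\{11,23\}$ violates \eqref{eq:recip}. Every other set of two or more primes gives $R<3.874$, and so does a single prime with $q\ge243$. This leaves $S=\{199\}$.

The five conjugates of $\theta$ are units, and three of them are negative at $\sigma$. Modulo any prime over $199$ they reduce to $3,7,18,47,123$. Only one of these is a quadratic nonresidue, which contradicts \eqref{eq:recip}.

\smallskip\noindent\emph{The field $24217$.}
Here $D>55$. The bound \eqref{eq:direct} is less than $3.874$ for a single prime with $q\ge59$, and for $\{5,q\}$ with $q\ge31$. It is also less than $3.874$ if $S$ has two primes of norm at least $17$. By \eqref{eq:recip}, only $\{5,23\}$ remains. For this set \eqref{eq:D} gives $D>124$, whereas $D=115$.

\smallskip\noindent\emph{The field $36497$.}
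If $S$ has two primes other than $(3,-1)$, then $R<2.8$. The unit $\eta=(\theta^2-2)(\theta^2-\theta-1)$ is totally positive.

Suppose $(3,-1)\notin S$. Then $S$ is a single prime with $q\equiv3\pmod4$. By \eqref{eq:D} and \eqref{eq:direct}, $35<q<79$. The primes in question are
\[(47,3),\ (47,-4),\ (59,20),\ (67,9),\ (71,-17),\ (67,20),\ (71,-10).\]
At the first five, $\eta$ is a nonresidue, contrary to \eqref{eq:recip}. At the last two, the unit $\theta$ is a nonresidue and the unit $\theta-1$ is a residue. Then \eqref{eq:recip} would give $\sigma(\theta)<0<\sigma(\theta-1)$.

Suppose $(3,-1)\in S$. Either $t=1$, or this prime is not $H$-split by \eqref{eq:split}. In both cases we may multiply the bound \eqref{eq:direct} by $2/3$. By \eqref{eq:D} and \eqref{eq:recip}, $S=\{3,q\}$ with $q>25$ and $q\equiv1\pmod4$. By \eqref{eq:direct}, $q<41$. So the second prime is $(29,-13)$ or $(37,17)$. The unit $\eta$ is a residue at both of these and a nonresidue at $(3,-1)$. This contradicts \eqref{eq:recip}.

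\smallskip\noindent\emph{The field $38569$.}
Here $D>21$. The bound \eqref{eq:direct} is less than $3.874$ whenever $\prod_Sb_\p<0.1378$. This covers single primes with $q\ge59$, the sets $\{7,q\}$ with $q\ge25$, pairs with norms at least $11$ and $13$, and all sets of three or more primes. By \eqref{eq:recip}, the remaining possibilities for $S$ are
\[\{(43,-12)\},\ \{(43,-18)\},\ \{(47,-6)\},\ \{(7,3),(13,-6)\},\ \{(7,3),(17,3)\}.\]
For the first four, the product of symbols in \eqref{eq:recip} is $-1$ on the totally positive unit $\theta+2$. For the last, it is $1$ on the unit $\theta-1$ and $-1$ on the unit $\theta^2+\theta-1$. This is impossible, since $\sigma(\theta)>1$ implies $\sigma(\theta^2+\theta-1)>0$.

\smallskip
Thus $n\le4$. Together with Proposition~\ref{prop:example}, this proves Theorem~\ref{thm:main}.\qed

\section{Degree bounds for higher dimensions}\label{sec:higher}

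Put $u_N=(N-1)s_N/s_{N-1}$. By Lemma~\ref{lem:area} and Proposition~\ref{prop:siegel}, an arithmetic reflection group with $k\neq\Q$ satisfies
\begin{equation}\label{eq:high}
u_N<t\,c_m^nd^{-N/2}\prod_\p(\nu_\p^0+\nu_\p^1).
\end{equation}
We have $u_4=4$, $u_5>4$, $u_{13}>8.5$, $u_{14}>8.5$ and $u_{N+2}=u_NN/(N-1)$.

\begin{thm}\label{thm:higher}
For every $N\ge4$, the totally real field of definition of an arithmetic reflection group in $\HH^N$ has degree at most $4$.
\end{thm}

\begin{proof}
Suppose $n\ge5$. Put $c'_m=c_m$ for even $m$ and $c_m'=c_m/\sqrt2$ for odd $m$. Then $c'_5=16\pi^2/3$, and $c'_{m+1}/c'_m\le\sqrt2\,c_6/c_5<2.36$ for $m\ge5$. On the other hand $d^{1/2n}>2.6$, by the least discriminants for $n=5,6$ and by \eqref{eq:k} for $n\ge7$. So \eqref{eq:high} and Lemma~\ref{lem:local}(b) give
\[R':=t\,(16\pi^2/3)^nd^{-2}\prod_\p b'_\p>4,\qquad\text{and hence}\quad\log R'>1.386 .\]

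We have $b'_\p\le b_q^*$ for odd $\p$, and $b'_\p\le\frac53b_q^*$ for dyadic $\p$. Hence $R'\le(20/9)^nd^{-1/2}R^*\le R^*$. By Lemma~\ref{lem:large}, $h\le128$.

Now use \eqref{eq:k} with weight $0.64$. The term $\log b'_\p-0.64w(q)$ is negative for odd $q<50$. For dyadic $q=2^f$ it is at most $0.018f$. By \eqref{eq:tails},
\[\log R'\le\log t+1.811n+5.362-1.36X .\]
Taking $E=H_0$ in \eqref{eq:E}, we see that the right side is at most
\[-2.466n+5.362+\log h+11.395/h.\]
This is negative if $2\le h\le128$, and also if $h=1$ and $n\ge7$. So $h=1$ and $n\le6$.

If $n=6$, then $t\le8$ and $d\ge300125$, so $\log R'<1.16$. If $n=5$ and $t=1$, then $d\ge14641$ and $\log R'<1.38$. If $n=5$ and $t\in\{2,4\}$, the units in Section~\ref{sec:quintic} show that $d\ge36497$. For $t=2$ this gives $\log R'<0.83$. For $t=4$, \eqref{eq:E} gives $X>11.36$, so $\log R'<0.36$. Each case is a contradiction.
\end{proof}

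Combining Theorems~\ref{thm:main} and~\ref{thm:higher} with Linowitz's bound $n\le7$ for $N=2$ \cite{Lin}, we obtain the following.

\begin{cor}
In every dimension $N\ge2$, the totally real field of definition of an arithmetic hyperbolic reflection group has degree at most $7$.
\end{cor}

In large dimensions \eqref{eq:high} excludes the fields of small degree as well.

\begin{thm}\label{thm:dim}
An arithmetic reflection group in $\HH^N$ with $N\ge13$ has $k=\Q$. In particular, it is not cocompact.
\end{thm}

\begin{proof}
Suppose $k\ne\Q$. By Theorem~\ref{thm:higher}, $2\le n\le4$. For $m\ge14$ we have $c_m\le c_{14}<537$. So \eqref{eq:high} and Lemma~\ref{lem:local}(c) give
\[8.5<537^n\,t\,\zeta_k(6)\,d^{-13/2}.\]

For $k=\Q(\sqrt5)$ we have $t=1$ and $\zeta_k(6)<1.001$, so the right side is less than $8.27$.

For the other fields, Lemma~\ref{lem:class} with $s=2$ gives $t\le1.36d$. So the right side is at most $1.36\cdot547^nd^{-11/2}$. Since $d\ge8$, $49$, $725$ for $n=2,3,4$ respectively, this is less than $4.4$.

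Hence $k=\Q$. An indefinite rational form in five or more variables is isotropic, so the group is not cocompact.
\end{proof}

Cocompact arithmetic reflection groups exist in every dimension up to $8$ (see \cite{Bel16} for Bugaenko's examples). The dimensions $9\le N\le12$ remain open.

\end{document}
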